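\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\balance}{balance}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Symmetrization in Milnor's cartography problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that rotationally symmetric disks are the hardest to flatten among all disks of curvature $K\ge0$ with a given bound on $\int\Phi(K)$, where $\Phi$ is any positive continuous function.
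In particular, Petrunin's sharp distortion bound for convex spherical regions extends to all disks with $0\le K\le 1$ and area less than $4\pi$, if the map is allowed to overlap itself.
For convex disks of area at most $2\pi$, no overlaps are needed.
\end{abstract}

\section{Introduction}

By a \emph{surface} we mean a smooth Riemannian manifold $\Omega$ diffeomorphic to the plane; it need not be complete.
We write $K$ for its Gauss curvature and $|x-y|_\Omega$ for its intrinsic distance.
A local homeomorphism $f\colon\Omega\to\RR^2$ will be called an \emph{$(L_1,L_2)$-chart} if
\[L_1\length\gamma\le\length(f\circ\gamma)\le L_2\length\gamma\]
for every curve $\gamma$ in $\Omega$; here $L_1,L_2>0$, and $L_2/L_1$ is the \emph{distortion ratio}.
Pulling back the Euclidean metric turns a chart into a bi-Lipschitz homeomorphism from $\Omega$ to a flat surface.
The chart is \emph{global} if, in addition, $|f(x)-f(y)|\ge L_1|x-y|_\Omega$ for all $x$ and $y$.
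In this case $f$ is a bi-Lipschitz embedding with constants $L_1$ and $L_2$.

We call $\Omega$ \emph{convex} if it is exhausted by smooth closed disks whose boundaries have positive geodesic curvature.
Central projection shows that the interior of a convex region in a hemisphere has this property.

Let $D_\rho$ be the disk of radius $\rho<\pi$ in the unit sphere.
John Milnor \cite{milnor} proved that the least distortion ratio of a global chart of $D_\rho$ is $\frac\rho{\sin\rho}$, and asked whether this ratio suffices for every convex spherical region of the same area.
Anton Petrunin \cite{petrunin} recently proved that it does.
He also announced, in the form of an exercise, that every surface with $K\equiv1$ and the same area has a chart with this ratio; the proof is not given there.
For variable curvature, the closest result is due to Mario Bonk and Urs Lang \cite{bonk-lang}.
If $\Omega$ is complete, $K\ge0$, and $\int K<2\pi$, it provides a global chart with the sharp ratio $2\pi/(2\pi-\int K)$.

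All three bounds follow from one symmetrization principle.
A \emph{model disk} is a disk $s<\rho$ with a metric $ds^2+J(s)^2d\phi^2$, where $J>0$ on $(0,\rho]$ and
\[J''+KJ=0,\qquad J(0)=0,\qquad J'(0)=1\]
for a piecewise continuous function $K\ge0$ on $[0,\rho]$.
Since $J$ is concave, polar coordinates give it a $(1,\frac{\rho}{J(\rho)})$-chart.
We call $\frac{\rho}{J(\rho)}$ the \emph{ratio} of the model disk.

Let $\II$ be $[0,\infty)$ or $[0,\kappa]$ with $\kappa\ge0$, and let $\Phi\colon\II\to(0,\infty)$ be continuous.
A surface or a model disk is \emph{$\Phi$-small} if its curvature takes values in $\II$ and
\[\int\Phi(K)\,dA\le2\pi.\]
Denote by $L(\Phi)$ the least upper bound of the ratios of $\Phi$-small model disks.

\begin{maintheorem}\label{thm:main}
If $L=L(\Phi)$ is finite, then every $\Phi$-small surface has a $(1,L)$-chart, and $L$ cannot be replaced by a smaller constant.

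If, in addition, $\Phi(k)\ge k$ for all $k\in\II$, then every convex $\Phi$-small surface has a global $(1,L)$-chart.
\end{maintheorem}

Here is a case in which the constant is explicit.
Let $C_{r,h}$ be the model disk of radius $r+h$ with $K=1$ for $s\le r$ and $K=0$ for $s>r$.
It is the cap $D_r$ with a flat collar of width $h$; we assume that $0<r<\pi$, $h\ge0$, and $\sin r+h\cos r>0$.

\begin{corollary}\label{cor:area}
Let $\Omega$ be a surface with $0\le K\le1$.
\begin{enumerate}
\item[(a)] If $\area\Omega\le\area D_\rho$ for some $\rho<\pi$, then $\Omega$ has a $(1,\frac\rho{\sin\rho})$-chart.
\item[(b)] If the area and the total curvature of $\Omega$ do not exceed those of $C_{r,h}$, then $\Omega$ has a $(1,\frac{r+h}{\sin r+h\cos r})$-chart.
\end{enumerate}
Both constants are sharp.
If $\Omega$ is convex and the area of $D_\rho$, respectively $C_{r,h}$, is at most $2\pi$, then the chart can be chosen global.
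\end{corollary}

For $K\equiv1$, part (a) gives both the theorem and the exercise of Petrunin.
For any other surface in (a), part (b) gives a strictly smaller constant.
The method also allows negative curvature, although here we do not claim sharpness.

\begin{theorem}\label{thm:two-sided}
Let $\Omega$ be a surface of area $2\pi a<\infty$ with $-c\le K\le\kappa$, where $c,\kappa\ge0$ and $\kappa a<2$.
Define $\tau\ge0$ and $\rho\in[0,\pi)$ by $\cosh\tau=1+ca$ and $\cos\rho=1-\kappa a$.
Then $\Omega$ has a $(\frac\tau{\sinh\tau},\frac\rho{\sin\rho})$-chart, where $\frac00$ is read as $1$.
\end{theorem}

In the proof, we attach a thin collar that makes the boundary convex.
We then minimize a functional of a function on the boundary.
The minimizer slices the disk into geodesic needles, and its Euler--Lagrange equation says that almost every needle is balanced.
Each balanced needle is compared with a radius of its own $\Phi$-small model disk.
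Finally, we replace the Jacobi field on each needle by an affine function and obtain the chart by integrating a closed $1$-form.

The balance condition and the passage to affine Jacobi fields are taken from Petrunin's paper; he traces his slicing to Gary Lawlor's proof of the isoperimetric inequality.
Decomposing a measure along the rays of a $1$-Lipschitz function is a standard tool of optimal transport; see Feldman and McCann \cite{feldman-mccann} and Klartag \cite{klartag}.
Using area as a parameter is customary for isoperimetric profiles; see Bavard and Pansu \cite{bavard-pansu}.

\section{Charts}

The following path-lifting argument is classical; compare Fritz John \cite{john}.

\begin{lemma}\label{lem:lift}
Let $f$ be an $(L_1,L_2)$-chart of $\Omega$.
Suppose that the closed $r$-ball about $x\in\Omega$ is compact, and let $B\subset\RR^2$ be the open disk of radius $L_1r$ about $f(x)$.
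Then there is a $\frac1{L_1}$-Lipschitz map $b\colon B\to\Omega$ such that $f\circ b=\id_B$, and $b\circ f=\id$ on every connected set $Z\ni x$ with $f(Z)\subset B$.
\end{lemma}

\begin{proof}
Lift the radial segments of $B$, starting at $x$.
The lifts are shorter than $r$, so they stay in a compact set and exist up to the end.
Their endpoints define a continuous right inverse $b$ of $f$.
It increases lengths by a factor of at most $1/L_1$, and $B$ is convex.
Finally, the set of fixed points of $b\circ f$ is open and closed in $Z$.
\end{proof}

\begin{observation}\label{obs:limit}
Suppose that $\Omega$ is an increasing union of open disks $\Omega_n$, each with an $(L_1,L_2)$-chart $f_n$.
Then $\Omega$ has an $(L_1,L_2)$-chart, which is global if all $f_n$ are global.
\end{observation}

\begin{proof}
After translations, a subsequence of $f_n$ converges locally uniformly to a map $f$.
The upper bound on lengths and the global lower bound pass to the limit.
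By \ref{lem:lift}, each point has a neighborhood on which $|f_n(x)-f_n(y)|\ge L_1|x-y|_\Omega$ for all large $n$.
The same holds for $f$.
This gives the lower bound on lengths and, by invariance of domain, shows that $f$ is a local homeomorphism.
\end{proof}

Milnor's lower bound remains valid for charts with overlaps.

\begin{lemma}\label{lem:milnor}
If a smooth model disk has a $(1,L)$-chart $f$, then $L\ge\frac\rho{J(\rho)}$.
\end{lemma}

\begin{proof}
Let $r<\rho$.
By \ref{lem:lift}, the image of $\{s<r\}$ contains a plane disk of radius $r$.
The Jacobian of $f$ does not change sign, so the image of the circle $\{s=r\}$ encloses a signed area of absolute value at least $\pi r^2$.
By the isoperimetric inequality for closed curves, its length is at least $2\pi r$.
Thus $L\,J(r)\ge r$; now let $r\to\rho$.
\end{proof}

\section{Model disks}

For a model disk, put
\[\alpha=\int_0^sJ,\qquad m=\int_0^sKJ=1-J'.\]
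So $2\pi\alpha$ and $2\pi m$ are the area and the total curvature of the concentric disk of radius $s$.
Take $\alpha$ as the parameter.
Then $dm/d\alpha=K$ and
\begin{equation}\label{eq:model}
J^2=2\int_0^\alpha(1-m)\,d\alpha,\qquad
s=\int_0^\alpha\frac{d\alpha}J,\qquad
\frac sJ=1+\frac1J\int_0^\alpha\frac mJ\,d\alpha.
\end{equation}
Conversely, given a piecewise continuous function $K(\alpha)\ge0$, these formulas define a model disk for each $\alpha$ before the first positive zero of $J$.
Its ratio $s/J$ is continuous in $\alpha$ and tends to $1$ as $\alpha\to0$.
If there is such a zero, then the ratio tends to $\infty$ there.
Note also that increasing the function $m$ decreases $J$ and increases the ratio.

\begin{lemma}\label{lem:cap}
Suppose that $C_{r_0,h_0}$ has area $2\pi a_0$, total curvature $2\pi m_0$, and ratio $L$.
Then there is $q\ge0$ such that $L(\Phi)=L$ for
\[\Phi(k)=\frac{1+qk}{a_0+qm_0},\qquad k\in[0,1].\]
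If $h_0=0$, then we can take $q=0$.
\end{lemma}

\begin{proof}
Note that $L>1$.
The disk $C_{r,h}$ has ratio $L$ if and only if
\[h\,(1-L\cos r)=L\sin r-r.\]
The right side is positive while $L\cos r\ge1$.
Hence these disks form a family $h=h(r)$, where $r$ runs over the interval defined by $L\cos r<1$ and $r\le L\sin r$.
Their area and total curvature, divided by $2\pi$, are
\[a=1-\cos r+h\sin r+\tfrac12h^2\cos r,\qquad m=1-\cos r.\]
Differentiating along the family, we get
\[\frac{d(r+h)}{dr}=-\frac{Lh\sin r}{1-L\cos r},\qquad
\frac{da}{dm}=-q(r),\quad\text{where}\quad q(r)=\frac{h\,(r+h)}{1-L\cos r}+\frac{h^2}2.\]
By the first formula, $r+h$ and $h$ are nonincreasing, and so is $q(r)$.
Thus $a$ is a convex function of $m$.
Taking $q=q(r_0)$, we obtain
\begin{equation}\label{eq:support}
a+qm\ge a_0+qm_0
\end{equation}
for every disk in the family.

Since $C_{r_0,h_0}$ is $\Phi$-small, $L(\Phi)\ge L$.
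Now consider a model disk with $0\le K\le1$ whose ratio exceeds $L$; let $2\pi a_1$ be its area and $2\pi m_1$ its total curvature.
Its function $m(\alpha)$ is at most $\min\{\alpha,m_1\}$.
Substitute the latter function in \eqref{eq:model}.
The resulting ratio reaches $L$ at some $a<a_1$, so we get a disk of our family with $a<a_1$ and $m\le m_1$.
By \eqref{eq:support}, $a_1+qm_1>a_0+qm_0$; that is, the given disk is not $\Phi$-small.
\end{proof}

\section{Balanced needles}

A \emph{needle} is a unit-speed geodesic $\gamma$, defined on $[0,\ell]$ with $\ell>0$, together with a solution $J$ of the Jacobi equation $J''+KJ=0$ that is positive on $(0,\ell)$.
Given a function $w\ge0$ on the ambient space, set
\[\balance_w(\gamma,J)=\int_0^\ell wJ\,ds-J'(0).\]
The needle is \emph{balanced} if this value is zero.
For constant $w$, this is the infinitesimal form of the balance in \cite{petrunin}.

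For $s_0\in[0,\ell)$, the \emph{straightening of $J$ from $s_0$} is the affine function
\[\tilde J(s)=J(s_0)+(s-s_0)\max\{J'(0),J'(s_0)\},\qquad s\ge s_0.\]
If $s_0=0$, then it is the tangent line to $J$ at $0$.
Put
\[\nu=\frac{\tilde J}{J},\qquad\sigma=\frac{\tilde J'-J'}{J},\qquad K_+=\max\{K,0\}.\]

\begin{lemma}\label{lem:needle}
Assume that $L=L(\Phi)<\infty$.
Consider a needle along which $K_+\in\II$ and $\Phi(K_+)\ge\frac1a>0$, and suppose that
\[\int_0^\ell\Phi(K_+)\,J\,ds\le J'(0).\]
Then $J(\ell)>0$.
Moreover, for $0\le s_0<s\le\ell$, the straightening from $s_0$ has the following properties.
\begin{enumerate}
\item[(a)] $\nu(s)\le L$ and $|\sigma(s)|\le L\sqrt{a/2}\,\max|K|$.
\item[(b)] If $K\ge-c$ on $[s_0,s]$, where $c\ge0$, then $\nu(s)\ge\frac\tau{\sinh\tau}$, where $\cosh\tau=1+ca$.
In particular, $\nu(s)\ge1$ if $K\ge0$ on $[s_0,s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
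Normalize $J$ so that $J'(0)=1$, and use the parameter $\alpha=\int_0^sJ$; note that $\alpha\le a$.
Regard $K_+$ as a function of $\alpha$.
Let $m=\int_0^\alpha K_+\,d\alpha$, and let $J_*$ and $s_*$ be the corresponding functions in \eqref{eq:model}.
The model disks they define are $\Phi$-small, since $\int\Phi(K_+)\,d\alpha\le1$.
Therefore $s_*/J_*\le L$, and hence $J_*$ has no zero in $(0,\alpha(\ell)]$.

We have $d(J^2)/d\alpha=2J'\ge2(1-m)$, so $J\ge J_*$ at equal values of $\alpha$.
Also, $J_*\le s_*$ implies $\alpha\le s_*^2/2$.
Thus
\begin{equation}\label{eq:J-lower}
J\ge J_*\ge s_*/L\ge\sqrt{2\alpha}/L.
\end{equation}
In particular, $J(\ell)>0$.

\smallskip\noindent\textit{(a).}
The difference $\tilde J'-J'(s)$ equals either $\int_0^sKJ$ or $\int_{s_0}^sKJ$.
Its absolute value is at most $\alpha\max|K|$, and \eqref{eq:J-lower} gives the bound on $\sigma$.
The same difference is at most $m$, so
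\[\nu-1=\frac1J\int_{\alpha(s_0)}^{\alpha}\frac{\tilde J'-J'}{J}\,d\alpha
\le\frac1{J_*}\int_0^\alpha\frac m{J_*}\,d\alpha=\frac{s_*}{J_*}-1\le L-1.\]

\smallskip\noindent\textit{(b).}
Divide $J$ and $\tilde J$ by the constant $\tilde J'\ge1$.
Now $J'(s_0)\le\tilde J'=1$, and the new parameter $\beta=\int_{s_0}^sJ$ is at most $a$.
Since $J'\le1+c\beta$, we have
\[J\le Q:=\sqrt{J(s_0)^2+2\beta+c\beta^2}.\]
Therefore
\[\nu=\frac1J\Bigl(J(s_0)+\int_0^\beta\frac{d\beta}J\Bigr)
\ge\frac1Q\Bigl(J(s_0)+\int_0^\beta\frac{d\beta}Q\Bigr)
=1-\frac1Q\int_0^\beta\frac{c\beta}Q\,d\beta.\]
The last expression is smallest when $J(s_0)=0$.
In that case it equals $\frac x{\sinh x}$, where $\cosh x=1+c\beta\le\cosh\tau$.
\end{proof}

\section{Slicing}

\begin{proposition}\label{prop:slicing}
Let $S$ be a smooth compact Riemannian disk whose boundary has geodesic curvature $k_g>0$.
Let $w\ge0$ be a bounded Borel function on $S$ with $\int_Sw\,dA=2\pi$.
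Assume that
\[J(\ell)>0\quad\text{for every needle in $S$ with}\quad\balance_w(\gamma,J)\le0.\leqno({*})\]
Then there is a Borel family of balanced needles $(\gamma_t,J_t)$, $t\in T\subset\RR$, with the following properties.
Each $\gamma_t\colon[0,\ell_t]\to S$ is a shortest path that ends on $\partial S$, the open arcs $\gamma_t((0,\ell_t))$ are disjoint, and
\begin{equation}\label{eq:fubini}
\int_Sg\,dA=\int_T\int_0^{\ell_t}g(\gamma_t(s))\,J_t(s)\,ds\,dt
\end{equation}
for every bounded Borel function $g$.
\end{proposition}

Since $k_g>0$, a shortest path from a boundary point to an interior point of $S$ is a geodesic; it meets $\partial S$ only at its starting point, and does so transversally.
We regard $S$ as a domain in a closed Riemannian $2$-manifold, so that geodesics extend indefinitely, but we measure distances in $S$.

\begin{proof}
Parametrize $\partial S$ by arc length $y$.
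For a Lipschitz function $\psi\colon\partial S\to\RR$ with $|\psi'|\le1$, set
\begin{align*}
u_\psi(x)&=\min_{y\in\partial S}\{\psi(y)+|x-y|_S\},\\
E(\psi)&=\int_{\partial S}\bigl(F(\psi')+k_g\psi\bigr)\,dy-\int_S(w-K)\,u_\psi\,dA,
\end{align*}
where $F$ is a primitive of $\arcsin$ on $[-1,1]$.
By the Gauss--Bonnet formula,
\begin{equation}\label{eq:GB}
\int_{\partial S}k_g\,dy=\int_S(w-K)\,dA,
\end{equation}
so adding a constant to $\psi$ does not change $E$.
Since $F$ is convex, $E$ is lower semicontinuous under uniform convergence.
Hence it has a minimizer $\psi$; fix one, and write $u=u_\psi$.

\smallskip\noindent\textit{Rays.}
A shortest path from $y\in\partial S$ to an interior point $x$ will be called a \emph{ray} if $u(x)=\psi(y)+|x-y|_S$.
Every interior point is the end of a ray.
The function $u$ is $1$-Lipschitz and grows at unit rate along rays, and initial arcs of rays are rays.

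If $u$ is differentiable at $x$, then a ray ending at $x$ has final velocity $\nabla u(x)$, so it is unique.
It is also unique if $x$ is an inner point of some ray.
Indeed, any ray ending at $x$, followed by the rest of the given ray, is again a ray, and so it has no corner.

Let $p(x)\in\partial S$ be the starting point of the ray ending at $x$.
The map $p$ is measurable and defined almost everywhere.
Denote by $\mu$ the image of the signed measure $(w-K)\,dA$ under $p$.

\smallskip\noindent\textit{First variation.}
By \eqref{eq:GB}, there is a function $\theta\colon\partial S\to\RR$ of bounded variation such that
\begin{equation}\label{eq:EL}
d\theta=k_g\,dy-\mu.
\end{equation}
Let $\bar\theta$ be the point of $[-\frac\pi2,\frac\pi2]$ nearest to $\theta$.
Choose the additive constant in $\theta$ so that $\int\sin\bar\theta\,dy=0$.
We claim that
\begin{equation}\label{eq:psi}
\psi'=\sin\bar\theta\quad\text{almost everywhere.}
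\end{equation}

Choose a function $\chi$ on $\partial S$ with $\chi'=\sin\bar\theta-\psi'$.
For $0\le\eps\le1$, the function $\psi+\eps\chi$ is a competitor.
If the minimum defining $u(x)$ is attained only at $p(x)$, then
\[u_{\psi+\eps\chi}(x)=u(x)+\eps\chi(p(x))+o(\eps).\]
These difference quotients are bounded by $\max|\chi|$.
Dominated convergence and \eqref{eq:EL} give
\[0\le\frac{d}{d\eps}\Big|_{\eps=0+}E(\psi+\eps\chi)
=\int\chi'\arcsin\psi'\,dy+\int\chi\,d\theta
=\int(\arcsin\psi'-\theta)\,\chi'\,dy.\]
The last integrand is
\[(\arcsin\psi'-\bar\theta)(\sin\bar\theta-\psi')+(\bar\theta-\theta)(\sin\bar\theta-\psi').\]
Both terms are nonpositive, and the first is negative unless $\psi'=\sin\bar\theta$.
This proves \eqref{eq:psi}.

\smallskip\noindent\textit{Directions of rays.}
Let $\mathbf t$ and $\mathbf n$ be the unit tangent and the inward normal of $\partial S$.
Suppose that a ray leaves $y$ with velocity
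\[\xi(y,\vartheta)=\sin\vartheta\;\mathbf t+\cos\vartheta\;\mathbf n,\qquad|\vartheta|<\tfrac\pi2.\]
Take a point $x\ne y$ on this ray close to $y$.
The distance from $x$ is smooth along $\partial S$ near $y$, and its derivative at $y$ is $-\sin\vartheta$.
The sum of this distance and $\psi$ has a minimum at $y$.
Hence, for some $C$ and all small $|\eps|$,
\begin{equation}\label{eq:touch}
\psi(y+\eps)-\psi(y)\ge\eps\sin\vartheta-C\eps^2.
\end{equation}
By \eqref{eq:psi}, it follows that $\bar\theta(y-)\le\vartheta\le\bar\theta(y+)$.
Since $|\vartheta|<\frac\pi2$, we get
\begin{equation}\label{eq:direction}
\theta(y-)\le\vartheta\le\theta(y+).
\end{equation}

Let $\ell(y,\vartheta)$ be the least upper bound of the lengths of rays with initial velocity $\xi(y,\vartheta)$.
We set $\ell(y,\vartheta)=0$ if there is no such ray or if $|\vartheta|\ge\frac\pi2$.
This function is Borel, since the initial velocities of rays of a given length form a locally closed set.

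\smallskip\noindent\textit{Absence of jumps.}
Suppose that $\theta$ jumps at $y$.
By \eqref{eq:EL},
\[\theta(y+)-\theta(y-)+\mu\{y\}=0.\]
If the jump is negative, then by \eqref{eq:direction} no ray starts at $y$.
So $\mu\{y\}=0$, a contradiction.

If the jump is positive, compute $\mu\{y\}$ in polar coordinates centered at $y$.
Let $I_\vartheta$ solve the Jacobi equation in the direction $\xi(y,\vartheta)$, with $I_\vartheta(0)=0$ and $I_\vartheta'(0)=1$.
Rays are minimizing, so $I_\vartheta>0$ on $(0,\ell)$, where $\ell=\ell(y,\vartheta)$.
We obtain
\[0=\int_{\theta(y-)}^{\theta(y+)}\Bigl[1+\int_0^\ell(w-K)I_\vartheta\,ds\Bigr]d\vartheta
=\int_{\theta(y-)}^{\theta(y+)}\Bigl[I'_\vartheta(\ell)+\int_0^\ell wI_\vartheta\,ds\Bigr]d\vartheta.\]
If $\ell=0$, then the bracket equals $1$.
Otherwise it is the balance of the reversed needle, with $J(s)=I_\vartheta(\ell-s)$.
Since $J(\ell)=0$, this balance is positive by $({*})$.
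Again we have a contradiction, so $\theta$ is continuous.

\smallskip\noindent\textit{The needles.}
Introduce a new parameter $t$ on $\partial S$ by $dt=dy+|d\theta|$.
Then $t\mapsto y(t)$ is a homeomorphism, the functions $y(t)$ and $\theta(t)$ are Lipschitz, and $\dot y+|\dot\theta|=1$ almost everywhere.
Put
\[\ell_t=\ell(y(t),\theta(t)),\qquad e(t,s)=\exp\bigl(s\,\xi(y(t),\theta(t))\bigr).\]
The map $e$ is locally Lipschitz.
By the uniqueness of rays, it is injective on $W=\{(t,s):0<s<\ell_t\}$.
By \eqref{eq:direction}, every interior point of $S$ has the form $e(t,s)$ with $0<s\le\ell_t$.
The graph $s=\ell_t$ is a null set, so $e(W)$ has full measure in $S$.

For almost every $t$, the absolute value of the Jacobian of $e$ is $|I_t(s)|$, where $I_t$ solves the Jacobi equation along $e(t,\cdot)$ and
\[I_t(0)=\dot y\cos\theta,\qquad I_t'(0)=\dot\theta-k_g\dot y.\]
Let us show that $I_t>0$ on $(0,\ell_t)$ for almost every $t$ with $\ell_t>0$.

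For such $t$ we have $|\theta|<\frac\pi2$.
If $\dot y=0$ and $\dot\theta=-1$, then, as a function of $y$, the angle $\theta$ has derivative $-\infty$ at $y(t)$.
Together with \eqref{eq:psi}, this contradicts \eqref{eq:touch}.
So either $\dot y>0$, or $\dot y=0$ and $\dot\theta=1$.
In both cases, $I_t(s)>0$ for small $s>0$.

After discarding countably many values, we may assume that $t$ is not isolated in $\{t':\ell_{t'}>c\}$ for any rational $c\in(0,\ell_t)$.
Suppose that $I_t$ vanishes at $s_1\in(0,c)$.
Then it changes sign there, so for all $t'\ne t$ close to $t$, the geodesic $e(t',\cdot)$ crosses $e(t,\cdot)$ at parameters close to $s_1$.
This contradicts the injectivity of $e$ on $W$.
The positivity follows.

By the area formula, $e$ sends the measure $I_t(s)\,ds\,dt$ on $W$ to $dA$.
Since $p(e(t,s))=y(t)$ on $W$, equation \eqref{eq:EL} becomes
\[-I_t'(0)=k_g\dot y-\dot\theta=\int_0^{\ell_t}(w-K)I_t\,ds\]
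for almost every $t$.
By the Jacobi equation, this means that $-I_t'(\ell_t)=\int_0^{\ell_t}wI_t\,ds$.
It remains to take
\[\gamma_t(s)=e(t,\ell_t-s),\qquad J_t(s)=I_t(\ell_t-s),\]
with $t$ in a suitable Borel set $T$ of full measure in $\{t:\ell_t>0\}$.
\end{proof}

\section{Development}

Consider the needles provided by \ref{prop:slicing}, and let $U$ be an open disk in the interior of $S$.
On each component of $\gamma_t^{-1}(U)$, straighten $J_t$ from the left end of that component.
This defines $\nu$ and $\sigma$ as measurable functions almost everywhere in $U$.

The next proposition replaces the fishbone map of \cite{petrunin}.
It requires no regularity of the set where the needles start.

\begin{proposition}\label{prop:development}
Suppose that $\sigma$ is bounded and $L_1\le\nu\le L_2$ in $U$, where $0<L_1\le1\le L_2$.
Then $U$ has an $(L_1,L_2)$-chart whose differential has singular values $1$ and $\nu$ almost everywhere.
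\end{proposition}

\begin{proof}
Let $v$ be the velocity field of the needles.
Complete it to a positively oriented orthonormal frame $v,v^\perp$, and put $\eta=\langle v^\perp,\cdot\,\rangle$.
Exterior derivatives below are taken in the sense of distributions in $U$.

Suppose that $g$ is a bounded measurable function on $U$ with the following property.
On almost every needle, $gJ$ is Lipschitz on each component of $\gamma^{-1}(U)$, and it vanishes at $s=0$ if $\gamma(0)\in U$.
If $(gJ)'/J$ is bounded, then
\begin{equation}\label{eq:parts}
d(g\eta)=\frac{(gJ)'}{J}\,dA.
\end{equation}
Indeed, let $\chi$ be a smooth function with compact support in $U$.
By \eqref{eq:fubini} and integration by parts on each component,
\[-\int_Ud\chi\wedge g\eta=-\iint(\chi\circ\gamma_t)'\,gJ_t\,ds\,dt=\iint(\chi\circ\gamma_t)\,(gJ_t)'\,ds\,dt.\]
There are no boundary terms, since at each end of a component either $\chi$ or $gJ_t$ vanishes.

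Choose a smooth positively oriented orthonormal frame on $S$.
It identifies each tangent plane with $\mathbb C$; regard this identification as a complex $1$-form $\Theta$.
Let $\omega$ be the connection form of the frame, so
\[d\Theta=-i\,\omega\wedge\Theta,\qquad d\omega=-K\,dA.\]
Since $(\sigma J)'=-J''=KJ$, formula \eqref{eq:parts} gives $d(\sigma\eta)=K\,dA$.
Thus $\omega+\sigma\eta$ is a bounded closed form on the disk $U$, and there is a locally Lipschitz function $\varphi$ such that
\[d\varphi=\omega+\sigma\eta.\]

Put $z=\Theta(v)$.
Along a geodesic we have $z'=-i\,\omega(v)z$.
By \eqref{eq:fubini}, a null set meets almost every needle in a set of zero length, so $\varphi'=\omega(v)$ along almost every needle.
Hence $e^{i\varphi}z$ is constant on each component of $\gamma_t^{-1}(U)$ for almost every $t$.
Since $((\nu-1)J)'=\sigma J$, formula \eqref{eq:parts} gives
\[d\bigl(ie^{i\varphi}z\,(\nu-1)\,\eta\bigr)=ie^{i\varphi}z\sigma\,dA.\]
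On the other hand, $\eta\wedge\Theta=-z\,dA$, and therefore
\[d(e^{i\varphi}\Theta)=ie^{i\varphi}(d\varphi-\omega)\wedge\Theta=-ie^{i\varphi}z\sigma\,dA.\]
The sum of these two $1$-forms is closed.
So there is a locally Lipschitz map $f\colon U\to\mathbb C$ with
\[df=e^{i\varphi}\bigl(\Theta+iz\,(\nu-1)\,\eta\bigr)=e^{i\varphi}\,\Theta\circ P,\]
where $P$ is the symmetric operator defined by $Pv=v$ and $Pv^\perp=\nu\,v^\perp$.

Fix $x_0\in U$ and $\eps>0$, and use the normal coordinates at $x_0$ defined by the frame.
Since $\varphi$ is continuous, at almost every point of a small coordinate disk the matrix of $e^{-i\varphi(x_0)}df$ is $\eps$-close to a symmetric matrix with eigenvalues in $[L_1,L_2]$.
Integrating along segments, we get
\begin{align*}
\bigl\langle e^{-i\varphi(x_0)}(f(x)-f(y)),\,x-y\bigr\rangle&\ge(L_1-\eps)\,|x-y|^2,\\
|f(x)-f(y)|&\le(L_2+\eps)\,|x-y|
\end{align*}
for almost all, and hence for all, pairs $x,y$ in this disk.
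Thus $f$ is locally injective, so it is a local homeomorphism.
As $\eps$ is arbitrary, $f$ is an $(L_1,L_2)$-chart.
\end{proof}

\section{Assembling the proofs}

By \ref{obs:limit}, it is enough to construct charts on the interiors of smooth closed disks $\Delta$ that exhaust $\Omega$.
In a thin outer collar of $\Delta$, write the metric as
\[dr^2+G(r,y)^2dy^2,\qquad0\le r\le\delta,\]
where $r$ is the distance to $\Delta$.
Here $K=-G_{rr}/G$, and the curves $r=\mathrm{const}$ have geodesic curvature $G_r/G$.

\begin{proof}[Proof of \ref{thm:main}]
\textit{Existence.}
Replace $G$ by $(1+H)G$, where $H(r)=e^{1/\delta-1/r}$.
Together with $\Delta$, the modified collar forms a smooth compact disk $S$.
Since $H\le1$, the area of the collar tends to zero with $\delta$.
Its curvature is
\[\hat K=K-\frac{H'}{1+H}\Bigl(\frac1{r^2}-\frac2r+\frac{2G_r}G\Bigr),\]
and $\partial S$ has geodesic curvature $G_r/G+\frac1{2\delta^2}$.
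So for small $\delta$ we have $\hat K\le K$ and $k_g>0$.
On $\Delta$, put $\hat K=K$.

The function $\hat K_+$ takes values in a compact part of $\II$ that does not depend on $\delta$.
Since $\Phi>0$, we have $\int_\Delta\Phi(K_+)\,dA<2\pi$.
Hence $\int_S\Phi(\hat K_+)\,dA\le2\pi$ for small $\delta$.
Choose $\lambda\ge1$ so that $w=\lambda\Phi(\hat K_+)$ has integral $2\pi$.

Lemma \ref{lem:needle} applies to every needle in $S$ with nonpositive balance, with the same constant $a=1/\min_S\Phi(\hat K_+)$.
In particular, $({*})$ holds, and \ref{prop:slicing} slices $S$ into balanced needles.
Let $U$ be the interior of $\Delta$.
By \ref{lem:needle}(a), $\sigma$ is bounded and $\nu\le L$ in $U$.
Since $K\ge0$ in $U$, part (b) gives $\nu\ge1$.
By \ref{prop:development}, $U$ has a $(1,L)$-chart.

\smallskip\noindent\textit{Sharpness.}
Take a $\Phi$-small model disk and decrease its radius slightly, so that $\int\Phi(K)\,dA<2\pi$.
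Approximate $K(\alpha)$, boundedly and almost everywhere, by smooth $\II$-valued functions that are constant near $0$.
By \eqref{eq:model}, we obtain smooth $\Phi$-small model disks with ratios arbitrarily close to the original one.
Now apply \ref{lem:milnor}.

\smallskip\noindent\textit{The convex case.}
We may assume that $\partial\Delta$ has positive geodesic curvature.
This time we attach a wide collar that is flat away from $\Delta$.
Choose a smooth function $\zeta\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$ and vanishes for $r\ge\delta$.
Put $\hat K=\zeta(r)K$ for $r\le\delta$, and $\hat K=0$ for $r\ge\delta$; as before, $\hat K=K$ on $\Delta$.
Replace $G$ by the solution of $\hat G_{rr}=-\hat K\hat G$ with the same initial data at $r=0$.
If $\delta$ is small, then $\hat G_r>0$ for all $r\ge0$.

Denote by $S_R$ the union of $\Delta$ and the collar $0\le r\le R$.
Since $\hat G_r>0$, the disk $S_R$ has $k_g>0$, the function $r$ is convex in the collar, and the retraction $S_R\to\Delta$ along the lines $y=\mathrm{const}$ is $1$-Lipschitz.

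Fix $\delta$ so small that $\int_{S_\delta}\Phi(\hat K)\,dA\le2\pi$, and fix $R>\max\{\delta,L\diam\Delta\}$.
On $S=S_R$, set $w=\lambda\Phi(\hat K)$ in $S_\delta$ and $w=0$ elsewhere, where $\lambda\ge1$ makes the integral equal to $2\pi$.
By the assumption on $\Phi$, we have $w\ge\hat K\ge0$.
So for a needle with nonpositive balance,
\[J'(s)=J'(0)-\int_0^s\hat KJ\ge\int_0^\ell wJ-\int_0^s\hat KJ\ge0.\]
Thus $J$ is nondecreasing, and $({*})$ holds.

Apply \ref{prop:slicing}, and let $U$ be the whole interior of $S$; now each $J_t$ is straightened from $0$.
Since $J_t$ is nondecreasing,
\[0\le\sigma\le s\max\hat K,\qquad1\le\nu\le1+s^2\max\hat K,\]
where $s\le\diam S$.
By \ref{prop:development}, $U$ has a chart $f$ with $L_1=1$.

Since $r$ is convex, a needle that meets $S_\delta$ does so in a single interval $[s_1,s_2]$.
Before $s_1$ the curvature vanishes.
Hence $\tilde J$ is also the tangent line to $J$ at $s_1$, and
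\[J'(s_1)=J'(0)=\int_{s_1}^{s_2}wJ\,ds.\]
Applying \ref{lem:needle}(a) to this part of the needle, we get $\nu\le L$ almost everywhere in $S_\delta$.
Therefore $f$ increases the lengths of curves in $\Delta$ by a factor of at most $L$.
In particular, $\diam f(\Delta)<R$.

Closed balls in $U$ with centers in $\Delta$ and radii less than $R$ are compact.
By \ref{lem:lift} with $Z=\Delta$, for all $x,y\in\Delta$ we have
\[|f(x)-f(y)|\ge|x-y|_U\ge|x-y|_\Delta;\]
the second inequality comes from the retraction.
So $f$ restricts to a global $(1,L)$-chart of the interior of $\Delta$.
\end{proof}

\begin{proof}[Proof of \ref{cor:area}]
The surface $\Omega$ is $\Phi$-small for the function $\Phi$ provided by \ref{lem:cap}; in (a) we use $D_\rho=C_{\rho,0}$.
If $a_0\le1$, then $m_0\le a_0\le1$, and
\[\Phi(k)\ge\frac{1+qk}{1+q}\ge k\quad\text{for } k\in[0,1].\]
So the required charts exist by \ref{thm:main}.

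To see sharpness, approximate the step function $K(\alpha)$ of $C_{r,h}$ from below by smooth nonnegative functions equal to $1$ near $0$.
This preserves the area and does not increase the total curvature.
The ratios converge, and \ref{lem:milnor} applies.
\end{proof}

\begin{proof}[Proof of \ref{thm:two-sided}]
Take $\Phi\equiv\frac1a$ on $[0,\kappa]$.
Then $L(\Phi)=\frac\rho{\sin\rho}$; this is clear for $\kappa=0$, and follows from \ref{lem:cap} by rescaling for $\kappa>0$.
Repeat the existence part of the proof of \ref{thm:main}.
There the condition $K\ge0$ was needed only for the inequality $\nu\ge1$.
In its place, \ref{lem:needle}(b) gives $\nu\ge\frac\tau{\sinh\tau}$.
\end{proof}

\section{Remarks}

Corollary \ref{cor:area}(b) interpolates between the bound of Petrunin, at $h=0$, and the bound of Bonk and Lang, as $h\to\infty$.
Indeed, suppose that $K\ge0$ and $\int K=2\pi(1-\cos r)$, where $0<r<\frac\pi2$.
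After rescaling, any precompact disk in $\Omega$ meets the assumptions of the corollary for large $h$.
Since
\[\frac{r+h}{\sin r+h\cos r}<\frac1{\cos r}=\frac{2\pi}{2\pi-\int K},\]
Observation \ref{obs:limit} provides a chart with the latter ratio.
If $\Omega$ is complete, then this chart is global by \ref{lem:lift}.

The main theorem does not require a pointwise upper bound on curvature.
For example, take $\Phi(k)=\mathrm{const}\cdot(1+k^p)$ with $p>1$, and optimize over rescalings of $\Omega$.
It follows that, for $K\ge0$, the best distortion bound in terms of $(\area\Omega)^{p-1}\int K^p$ is the same for all surfaces as for model disks.

\medskip

In \ref{thm:two-sided}, the chart cannot always be made global, even for convex surfaces.
An ideal quadrilateral in the hyperbolic plane has area $2\pi$, so it has a chart with distortion ratio $\sqrt3/\ln(2+\sqrt3)<1.32$.
Choose a point $o$ inside, and take the points at distance $R$ from $o$ in the directions of the four vertices.
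Their mutual distances are $2R-O(1)$.
Their images lie within $L_2R$ of $f(o)$, so two of the images are at most $\sqrt2L_2R$ apart.
Thus every global chart has distortion ratio at least $\sqrt2$.

We have not treated the equality case in \ref{thm:main}, and we do not know whether the condition $\Phi(k)\ge k$ is needed in its second part.
When the curvature changes sign, \ref{thm:two-sided} pays for the two signs separately, which may be wasteful.

\begin{question}
Does every surface with $|K|\le1$ and the area of $D_\rho$ have a chart with distortion ratio at most $\frac\rho{\sin\rho}$?
\end{question}

\end{document}
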